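# Steady water waves with closed particle paths, and with any other drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on water of any finite depth there are exact periodic gravity waves, arbitrarily close to stagnation, in which every particle path is closed. More generally, any smooth dependence of the particle drift on depth is realized by a continuum of waves that runs from a flat surface to stagnation at the surface. The same estimate shows that a periodic channel bounded by two smooth graphs carries exactly one steady unidirectional Euler flow with prescribed particle periods, and that this flow is smooth. No smallness is assumed anywhere.

## 1 Introduction

Elementary accounts of water waves draw the particles as travelling round closed orbits. Among exact solutions of the Euler equations this picture is the exception. It is correct for Gerstner's waves [11], which exist at every amplitude up to a cusped profile, but only on infinitely deep water. Irrotational waves carry their particles forward [23, 3]. Ehrnström [9] proved that the same is true on finite depth whenever the vorticity is non-positive. Under restrictions on the slope or the amplitude, he also proved that the drift grows towards the surface. For linear waves with large positive vorticity, individual orbits may close [10].

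This leaves the basic question of which drifts are possible at all. In particular, do Gerstner's waves have a counterpart on finite depth?

For small amplitudes such a counterpart goes back to Dubreil-Jacotin [8]. Expansions were computed in [17], and expansions with a prescribed drift on deep water in [20]. The theory of large waves with vorticity, begun by Constantin and Strauss [5] and carried further in [16, 24], prescribes the vorticity function. It does not reach this question, because the vorticity needed to produce a given drift is unknown and changes with the amplitude. To our knowledge there is no earlier large-amplitude result on finite depth.

We show that the drift is a free datum. For every depth and every smooth drift profile there is a continuum of smooth symmetric waves with exactly that drift, along which the largest horizontal velocity at the surface tends to the wave speed (Theorem 4.2). Zero drift gives waves in which all paths are closed (Corollary 4.3).

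Two features separate this from the theory with prescribed vorticity. No hypothesis on the data is needed for bifurcation. Moreover, stagnation never appears first at the bed or inside the fluid, as it does in the computations of [15].

Behind these results lies a statement about fixed boundaries. In a periodic channel between two graphs, the steady unidirectional Euler flows are in one-to-one correspondence with their period functions (Theorem 4.1). Prescribing the periods instead of the vorticity gives a nonlocal equation of the kind introduced in plasma physics by Grad, Hu and Stevens [13]. Variational methods for such equations were developed in [18]. Smooth solutions near a given one were obtained by Constantin, Drivas and Ginsberg [6]; see also the local description of steady flows in [2]. Theorem 4.1 holds for all data.

The difficulty is to exclude stagnation while knowing nothing about the vorticity. The new tool is an identity for the Dirichlet integral of $\log(c-u)$, where $c$ is the wave speed and $u$ the horizontal velocity. Once the periods are prescribed, the derivative of the vorticity drops out of this identity. A borderline Sobolev inequality, together with the fact that the vorticity is constant on streamlines, then gives pointwise bounds.

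Section 2 formulates the problem, Section 3 contains the estimates, and Section 4 the main results. Section 5 describes the particle paths in two examples. Section 6 comments on the scope of the results and on what remains open.

## 2 Mathematical formulation

We take the wavelength to be $2\pi$ and write $\mathbb T=\mathbb R/2\pi\mathbb Z$. Smooth means $C^\infty$. In a frame moving with speed $c>0$ the flow is steady and occupies
$$\Omega=\{(x,y)\in\mathbb T\times\mathbb R:\ \beta(x)<y<\eta(x)\}.$$
Its velocity in that frame is $(u-c,v)$. As in [5, 9] the flow is assumed to be *unidirectional*:
$$w:=c-u>0\quad\text{in }\overline\Omega .$$
Let $p$ be minus the usual stream function, so that $p_x=v$ and $p_y=w$. We have $p=0$ on the top and $p=p_0<0$ on the bed. The Euler equations say that the vorticity $v_x-u_y=\Delta p$ is a function $\gamma(p)$.

We use $q=x$ and $p$ as coordinates, and describe the streamlines by their height $y=h(q,p)$, defined on $R=\mathbb T\times[p_0,0]$. Then $h_p=1/w$, and the equation $\Delta p=\gamma(p)$ becomes
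$$\mathcal N(h):=\partial_q\Big(\frac{h_q}{h_p}\Big)-\partial_p\Big(\frac{1+h_q^2}{2h_p^2}\Big)=-\gamma(p).\tag{2.1}$$
A particle on the streamline $p$ crosses one wavelength in the time
$$T(p)=\int_{\mathbb T}h_p\,dq .\tag{2.2}$$
Given a smooth positive function $T$ on $[p_0,0]$, a *flow with period function $T$* is a function $h\in C^2(R)$ with $h_p>0$ which satisfies (2.2), and satisfies (2.1) for some $\gamma$. The vorticity is thus one of the unknowns.

A *gravity wave* of mean depth $d$ is a flow for which $\beta=0$, the mean of $\eta$ is $d$, and Bernoulli's condition holds at the surface:
$$\frac{1+h_q^2}{2h_p^2}+gh=\text{const}\quad\text{on }p=0.\tag{2.3}$$
Label each streamline by its mean height $b=\frac1{2\pi}\int_{\mathbb T}h\,dq\in[0,d]$. Seen from the fixed frame, a particle returns to its initial height after the time $T$, displaced horizontally by
$$D(b)=cT-2\pi .\tag{2.4}$$
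We call $D$ the *drift*. Necessarily $D>-2\pi$, and the paths at level $b$ are closed exactly when $D(b)=0$.

For waves we measure velocities in units of $c$. This makes the wave speed equal to $1$ and replaces $g$ in (2.3) by
$$\lambda=g/c^2 .$$
Since $db/dp=T/2\pi$, we then have $dp=2\pi\,db/(2\pi+D(b))$. Prescribing $d$ and $D$ is therefore the same as prescribing $p_0$ and $T$. The parameter $\lambda$ remains free.

A subscript $R$ on $\nabla$ or $\operatorname{div}$ will refer to the variables $(q,p)$. As in [4], equation (2.1) is variational:
$$\mathcal N(h)=\operatorname{div}_R W'(\nabla_Rh),\qquad W(\xi_1,\xi_2)=\frac{1+\xi_1^2}{2\xi_2}.$$
The Hessian $W''$ has first entry $1/\xi_2$ and determinant $\xi_2^{-4}$, so $W$ is strictly convex for $\xi_2>0$. Put $A=W''(\nabla_Rh)$. Differentiating (2.1), and for waves also (2.3), with respect to $q$ gives
$$\operatorname{div}_R(A\nabla_Rh_q)=0\ \text{ in }R,\qquad (A\nabla_Rh_q)_2=\lambda h_q\ \text{ on }p=0 .\tag{2.5}$$

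Finally, let
$$Pf=f-\frac1{2\pi}\int_{\mathbb T}f\,dq,\qquad H(p)=\frac1{2\pi}\int_{\mathbb T}\beta\,dq+\frac1{2\pi}\int_{p_0}^pT .$$
The flows with period function $T$ over the bed $\beta$ have the form $h=H+\varphi$, where $P\varphi=0$ and $P\mathcal N(h)=0$. We fix $\alpha\in(0,1)$, and write $\mathring C^{k,\alpha}$ for the functions of class $C^{k,\alpha}$ with $Pf=f$.

## 3 The horizontal velocity in a flow with given periods

This section contains three lemmas, whose proofs follow after the statements. The function $T$ is fixed, and all constants may depend on it.

Let $V=|\nabla p|$ be the speed in the moving frame, let $\ell=\log V$, and let $\theta=\arctan h_q$ be the inclination of the streamlines. Thus $w=V\cos\theta$. The symbol $\oint$ denotes integration over one period of a streamline, in the direction of increasing $x$. Arc length is $ds$, and $dt=h_p\,dq=ds/V$ is the element of time, so that $dx\,dy=dt\,dp$. Define
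$$\Gamma(p)=\oint V^2dt,\qquad K(p)=\oint V^{-2}dt,\qquad J(p)=-2\oint V^{-2}d\theta,$$
and
$$I=\iint_\Omega|\nabla\log w|^2\,dx\,dy .$$

**Lemma 3.1.** *Let $h$ be a smooth flow with period function $T$.*

*i) We have*
$$I=-\int_{p_0}^0\gamma\,T'\,dp-\Big[\oint h_q\,d\ell\Big]_{p=p_0}^{p=0}.\tag{3.1}$$

*ii) On every streamline $\Gamma'=\gamma T$ and $\gamma K=J-T'$. If $|h_q|\le M$, then*
$$\gamma^2\le C(M)\,\Gamma\oint|\nabla\log w|^2dt .\tag{3.2}$$

*iii) Suppose that the bed is flat. Then $J(p)\ge0$, and equality for some $p>p_0$ forces $\theta\equiv0$ below that streamline. With $C$ depending only on $T$,*
$$\sup\Gamma\le C\,\Gamma(0),\qquad I\le C\,\Gamma(0)-\oint_{p=0}h_q\,d\ell .\tag{3.3}$$

When all particles have the same period, (3.1) expresses $I$ by boundary values alone. A bound on $I$ just fails to control $\log w$ by Sobolev embedding. The next lemma shows that it does control $\log w$ for solutions.

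**Lemma 3.2 (The horizontal velocity).** *Let $h$ be a smooth flow with period function $T$, and assume that $|\beta'|,|\eta'|\le M$ and $1/M\le\eta-\beta\le M$.*

*i) We have $|h_q|\le M$ and*
$$\sup_p\|\log w(\cdot,p)\|_{H^{1/2}(\mathbb T)}\le C(M)(1+\sqrt I).$$

*ii) Assume also that $I\le M$, and that one of the following holds:*

*(a) $|\beta''|,|\eta''|\le M$;*

*(b) $\beta=0$, and $|\ell_q|\le M$ on $p=0$.*

*Then there are $C$ and $\sigma\in(0,1)$, depending only on $M$ and $T$, such that*
$$C^{-1}\le w\le C,\qquad \|\nabla_Rh\|_{C^{\sigma}(R)}\le C .$$

The last lemma says that the unknown vorticity does not disturb Schauder theory. In it, $\lambda$ may be any real number.

**Lemma 3.3.**

*i) Let $A\in C^{1,\alpha}(R)$ be symmetric and positive definite. Let $\mathcal B\varphi$ be the restriction to $p=0$ of either $\varphi$ or $P(A\nabla_R\varphi)_2-\lambda\varphi$. Then*
$$\varphi\mapsto\big(P\operatorname{div}_R(A\nabla_R\varphi),\ \varphi|_{p=p_0},\ \mathcal B\varphi\big)$$
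*is Fredholm of index zero from $\mathring C^{2,\alpha}(R)$ to $\mathring C^{\alpha}(R)\times\mathring C^{2,\alpha}(\mathbb T)\times\mathring C^{j,\alpha}(\mathbb T)$, where $j=2$ or $j=1$ respectively. If the operator commutes with $q\mapsto-q$, the same holds on even functions.*

*ii) Let $h\in C^{2,\alpha}(R)$ be a flow with period function $T$ such that $\|h\|_{C^{1,\sigma}}+\sup w\le M$. Assume either that $\beta$ and $\eta$ are smooth, or that $h$ is a wave with $|\lambda|\le M$. Then $h$ is smooth. Each of its $C^k$ norms is bounded in terms of $M$, $\sigma$, $k$ and, in the first case, finitely many derivatives of $\beta$ and $\eta$.*

**Proof of Lemma 3.1.** Since $p_y+ip_x=Ve^{-i\theta}$, the equation $\Delta p=\gamma$ can be written as
$$\bar\partial(\ell-i\theta)=\mu:=\frac{i\gamma e^{i\theta}}{2V},\qquad \bar\partial=\tfrac12(\partial_x+i\partial_y).\tag{3.4}$$
Let $n=\nabla p/V$. Then $2\bar\partial=e^{i\theta}(\partial_s+i\partial_n)$, so (3.4) is equivalent to
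$$\ell_s=-\theta_n,\qquad \ell_n=\theta_s+\gamma/V.\tag{3.5}$$
For any vector field $Z$, the divergence theorem gives
$$\frac d{dp}\oint Z\cdot n\,ds=\oint\operatorname{div}Z\,dt .\tag{3.6}$$

i) Differentiating $\Delta p=\gamma(p)$ in $y$ gives $\Delta w=\gamma'w$. Hence
$$\Delta\log w=\gamma'-|\nabla\log w|^2 .$$
By (3.5), $\partial_n\log w=\gamma/V+\theta_s+h_q\ell_s$. With $Z=\nabla\log w$, formula (3.6) becomes
$$\frac d{dp}\Big(\gamma T+\oint h_q\,d\ell\Big)=\gamma'T-\oint|\nabla\log w|^2dt .$$
The terms $\gamma'T$ cancel, and integration in $p$ gives (3.1).

ii) The choice $Z=\nabla p$ gives $\Gamma'=\gamma T$. Next take $Z=n/V$, whose flux is $T$. Since $\operatorname{div}n=-\theta_s$, we have $\operatorname{div}Z=-2\theta_s/V-\gamma/V^2$. Therefore $T'=J-\gamma K$.

For (3.2), multiply (2.1) by $h_p$ and integrate in $q$. The term $h_{qq}$ integrates to zero, leaving
$$\gamma T=\oint\Big(2h_q\frac{h_{pq}}{h_p}-(1+h_q^2)\frac{h_{pp}}{h_p^2}\Big)dq .$$
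Here $h_{pq}/h_p=-(\partial_x+h_q\partial_y)\log w$ and $h_{pp}/h_p^2=-\partial_y\log w$. Thus
$$|\gamma|\le C\oint|\nabla\log w|\,w\,dt,$$
and (3.2) follows from the Cauchy–Schwarz inequality and $w\le V$.

iii) Let $B(p)$ be a primitive of $\gamma$, and let $\Pi=B-V^2/2$ be the dynamic pressure. By (3.5),
$$\Pi_s=V^2\theta_n,\qquad \Pi_n=-V^2\theta_s .$$
This is the first-order form of the equation $\operatorname{div}(V^2\nabla\theta)=0$ used by Hamel and Nadirashvili [14].

On a fixed streamline, $V^{-2}=1/(2B-2\Pi)$. Hence $V^{-2}=G(\Pi)$ there, for some smooth $G:\mathbb R\to\mathbb R$ with $G'>0$. Since $\theta=0$ on the bed, Stokes' theorem applied to $G(\Pi)\,d\theta$ gives
$$J=2\iint G'(\Pi)\,V^2|\nabla\theta|^2\,dx\,dy,$$
the integral being taken below the streamline. This proves the claims about $J$.

Since $T^2\le K\Gamma$, part ii) now yields
$$\Gamma'=\frac{T(J-T')}{K}\ge-\frac{|T'|}{T}\,\Gamma .$$
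This gives the first bound in (3.3). For the second, write $\int\gamma T'dp=\int\Gamma'\,(T'/T)\,dp$ in (3.1) and integrate by parts. ∎

**Proof of Lemma 3.2.** i) The bound on $h_q$ is the maximum principle for the first equation in (2.5). Thus $\Omega$ is a Lipschitz domain and every streamline is a Lipschitz graph, with constants controlled by $M$.

Since $\iint_\Omega w=2\pi|p_0|$, Jensen's inequality bounds the mean of $\log w$ over $\Omega$ from above. Since $\oint dq/w=T$, it also bounds the mean of $\log w$ over the top from below. The two means differ by at most $C\sqrt I$, by the trace and Poincaré inequalities. Hence
$$\|\log w\|_{H^1(\Omega)}\le C(1+\sqrt I).$$
Extend $\log w$ to $H^1(\mathbb T\times\mathbb R)$, straighten a given streamline by a vertical shear, and apply the trace theorem. This proves i).

ii) We use the Lebedev–Milin inequality [19]: for real $f\in H^{1/2}(\mathbb T)$ with Fourier coefficients $\hat f_k$,
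$$\log\Big(\frac1{2\pi}\int_{\mathbb T}e^f\Big)\le\hat f_0+\frac12\sum_k|k||\hat f_k|^2 .$$
Together with i), it shows that $\oint w^k\,dq\le C_k$ for every $k\in\mathbb Z$, uniformly in $p$. In particular $\Gamma=\oint(1+h_q^2)\,w\,dq\le C$. By (3.2),
$$\int_{p_0}^0\gamma^2dp\le C .$$

Let $B_\rho$ be a disc of radius $\rho\le1$ whose centre has abscissa $x_0$. Because $\gamma$ depends on $p$ alone,
$$\iint_{B_\rho\cap\Omega}|\mu|^2\le\int_{p_0}^0\gamma^2\int_{|q-x_0|<\rho}w^{-3}\,dq\,dp\le C\rho^{1/2},$$
where we used the Cauchy–Schwarz inequality and $k=-6$. It follows that
$$\iint_{B_\rho\cap\Omega}|\mu|\le C\rho^{5/4}.\tag{3.7}$$

With $z=x+iy$, let
$$S(z)=\frac1{2\pi}\iint_\Omega\cot\frac{z-z'}2\;\mu(z')\,dx'dy' ,$$
so that $\bar\partial S=\mu$. The kernel is $O(r^{-1})$ and its gradient is $O(r^{-2})$, where $r$ is the distance from $z$ to $z'$ on the cylinder. Summing (3.7) over dyadic annuli gives $\|S\|_{C^{1/4}(\overline\Omega)}\le C$. By (3.4), the function
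$$\Psi=\ell-i\theta-S$$
is holomorphic in $\Omega$.

In case (a), $\operatorname{Im}\Psi$ has bounded $C^{1/4}$ seminorm on $\partial\Omega$. In case (b) we first reflect in the bed, extending $\ell$ evenly and $\theta$ oddly, and carry out the construction of $S$ and $\Psi$ in $\{|y|<\eta(x)\}$. The extended $\ell-i\theta$ is Lipschitz, since $\theta=0$ on the bed. Then $\operatorname{Re}\Psi$ has bounded $C^{1/4}$ seminorm on the boundary.

A harmonic function in a Lipschitz domain with Hölder continuous boundary values is Hölder continuous up to the boundary [12, Theorem 8.29]. So in either case one of $\operatorname{Re}\Psi$ and $\operatorname{Im}\Psi$ has bounded $C^\sigma$ seminorm, for some $\sigma=\sigma(M)\le1/4$. The interior gradient estimate gives
$$|\Psi'|\le C\operatorname{dist}(\cdot,\text{boundary})^{\sigma-1}.$$
Integrating this along paths that leave the boundary non-tangentially bounds the $C^\sigma$ seminorm of $\Psi$.

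Thus $\ell$, $\theta$ and $\log w$ have bounded $C^\sigma$ seminorms. By (2.2), $w=2\pi/T(0)$ at some point of the top, so $C^{-1}\le w\le C$ everywhere. The map $(x,y)\mapsto(q,p)$ is now uniformly bi-Lipschitz, and $\nabla_Rh=(\tan\theta,1/w)$ is bounded in $C^\sigma(R)$. ∎

**Proof of Lemma 3.3.** We use the Schauder theory for equations in divergence form [1, §9]. Let $k\ge0$, let $A$ and $Z$ be of class $C^{k,\alpha}$, and let $\operatorname{div}_R(A\nabla_R\omega+Z)=0$ weakly. Suppose that on each boundary component either $\omega$ is given in $C^{k+1,\alpha}$, or $(A\nabla_R\omega+Z)_2$ is given in $C^{k,\alpha}$. Then $\omega\in C^{k+1,\alpha}(R)$, and its norm is controlled by the norms of these data, the norm of $Z$, and $\sup|\omega|$.

i) Let $f=P\operatorname{div}_R(A\nabla_R\varphi)$. Differentiation in $q$ removes the projection:
$$\operatorname{div}_R\big(A\nabla_R\varphi_q+A_q\nabla_R\varphi-(f,0)\big)=0 .$$
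It does the same in the boundary conditions. Hence $\|\varphi_q\|_{C^{1,\alpha}}\le CN$, where $N$ is the norm of the image of $\varphi$ plus $\|\varphi\|_{C^{1,\alpha}}$.

The undifferentiated equation now reads
$$A_{22}\varphi_{pp}=m(p)+r,\qquad \|r\|_{C^\alpha}\le CN .$$
Divide by $A_{22}$ and integrate in $q$. Since $\int\varphi_{pp}\,dq=0$, we get $\|m\|_{C^\alpha}\le CN$. Therefore $\|\varphi\|_{C^{2,\alpha}}\le CN$, and the operator is semi-Fredholm.

The same is true along the straight homotopy to $A=\mathrm{Id}$, $\lambda=0$. At its end we have the Dirichlet or the mixed problem for the Laplacian, which commutes with $P$ and is invertible. The index is therefore zero. The homotopy preserves the symmetry $q\mapsto-q$.

ii) Suppose that $h$ is bounded in $C^{k,\sigma}$ for some $k\ge1$. By (2.5), $h_q$ is bounded in $C^{k,\sigma}$. Equation (2.1) then reads
$$A_{22}h_{pp}=-\gamma(p)+r,$$
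with $r$ bounded in $C^{k-1,\sigma}$. Dividing by $A_{22}$ and using $\int h_{pp}\,dq=T'$, we bound first $\gamma$ and then $h_{pp}$ in $C^{k-1,\sigma}$. Thus $h$ is bounded in $C^{k+1,\sigma}$, and induction completes the proof. ∎

## 4 Prescribing the drift

We now state the main results. The proofs are again given at the end of the section. We begin with fixed boundaries, where the only hypothesis is the necessary one that the periods account for the area of the channel.

**Theorem 4.1.** *Let $\beta<\eta$ be smooth functions on $\mathbb T$, and let $T$ be a smooth positive function on $[p_0,0]$ with*
$$\int_{p_0}^0T\,dp=\int_{\mathbb T}(\eta-\beta)\,dx .$$
*Then $\Omega$ carries exactly one flow with period function $T$, and this flow is smooth.*

For a free surface, sets of waves are given the topology of $(\lambda,h)\in\mathbb R\times C^{2,\alpha}(R)$. Let $\theta_*\approx28.3^\circ$ be the root in $(0,\pi/2)$ of
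$$4\tan\theta=\pi-2\theta .$$

**Theorem 4.2.** *Let $g,d>0$, and let $D:[0,d]\to(-2\pi,\infty)$ be any smooth function. There is a connected set $\mathcal C$ of smooth gravity waves of mean depth $d$ and drift $D$ with the following properties.*

*i) Exactly one member of $\mathcal C$ has a flat surface. All the others are symmetric about $x=0$, and each of their streamlines above the bed has negative slope for $0<x<\pi$.*

*ii) For each $\delta>0$, the members with $u\le(1-\delta)c$ on the surface form a compact set, in every $C^k$. In particular their speeds lie between two positive constants, and they satisfy $u\le(1-\delta')c$ in the whole fluid for some $\delta'>0$.*

*iii) The set reaches stagnation at the surface:*
$$\sup_{\mathcal C}\ \max_{y=\eta(x)}\frac uc=1 .$$

*iv) Suppose that along a sequence in $\mathcal C$ the maximum in iii) tends to $1$, while the inclination of the surface stays at most $\theta_0<\pi/2$. Then $u/c\to1$ at the crest, the vorticity at the surface tends to $+\infty$, and $\theta_0\ge\theta_*$.*

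Since $\mathcal C$ is connected, iii) and iv) show that every angle in $(0,\theta_*)$ is the maximal inclination of some wave in $\mathcal C$, whatever the depth and the drift. For $D\equiv0$ the flat member is water at rest, and connectedness gives the following.

**Corollary 4.3 (Closed paths).** *For every $g,d>0$ and every $r\in(0,1)$ there is a smooth symmetric gravity wave of mean depth $d$ in which all particle paths are closed and the largest horizontal velocity at the surface is $rc$. There is also such a wave with any prescribed maximal inclination in $(0,\theta_*)$.*

**Proof of Theorem 4.1.** Let $h$ be a flow with period function $T$. Let $\tilde h\in C^1(R)$ have the same boundary values, with $\tilde h_p>0$ and $\int_{\mathbb T}(\tilde h-h)\,dq=0$ for all $p$. By convexity and (2.1),
$$\iint_R\big(W(\nabla_R\tilde h)-W(\nabla_Rh)\big)\ge\iint_R\gamma(p)(\tilde h-h)=0,\tag{4.1}$$
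with equality only for $\tilde h=h$. This proves uniqueness.

For existence, let $0\le\tau\le1$ and look for $\varphi\in\mathring C^{2,\alpha}(R)$ with
$$P\mathcal N(H+\varphi)=0,\qquad \varphi|_{p=p_0}=\tau P\beta,\qquad \varphi|_{p=0}=\tau P\eta,\qquad H'+\varphi_p>0 .$$
The corresponding boundaries $\beta^\tau<\eta^\tau$ satisfy the geometric hypotheses of Lemma 3.2, including (a), with one constant $M$. For $\tau=0$ we have the solution $\varphi=0$.

The linearization at a solution is the Dirichlet operator of Lemma 3.3 i). An element $\omega$ of its kernel has zero mean in $q$, so multiplying its equation by $\omega$ gives $\iint A\nabla_R\omega\cdot\nabla_R\omega=0$. The linearization is therefore invertible, and the set of $\tau$ for which a solution exists is open.

To see that this set is closed, we bound the solutions uniformly. They are smooth by Lemma 3.3 ii). Apply (4.1) with
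$$\tilde h=\beta^\tau+(\eta^\tau-\beta^\tau)\,\frac{H(p)-H(p_0)}{H(0)-H(p_0)} .$$
This gives $\int\Gamma\,dp=2\iint_RW(\nabla_Rh)\le C$. By (3.2) and the Cauchy–Schwarz inequality,
$$\int_{p_0}^0|\gamma|\,dp\le C\sqrt I .$$
Since $\ell-\log w$ is a function of $h_q$, Lemma 3.2 i) gives, on each boundary,
$$\Big|\oint h_q\,d\ell\Big|=\Big|\oint h_{qq}\log w\,dq\Big|\le C(1+\sqrt I).$$
Now (3.1) yields $I\le C(1+\sqrt I)$, so $I\le C$. Lemmas 3.2 ii) and 3.3 ii) bound $h$ in every $C^k$ and bound $h_p$ from below, uniformly in $\tau$. Hence there is a solution for $\tau=1$. ∎

**Proof of Theorem 4.2.** We use the following form of the global bifurcation theorem [22, Theorem 4.3], which extends [7, 21].

> Let $X,Y$ be Banach spaces, let $\mathcal O\subset X$ be an open connected neighbourhood of $0$, and let $F:\mathbb R\times\mathcal O\to Y$ be smooth. Assume that $F(\lambda,0)=0$ and that $F_\varphi$ is everywhere Fredholm of index zero. Assume that the kernel of $F_\varphi(\lambda_1,0)$ is spanned by $\varphi_*\neq0$, and that $F_{\lambda\varphi}(\lambda_1,0)\varphi_*$ is not in its range. Then $(\lambda_1,0)$ lies in the closure $\Sigma$ of $\{F=0,\ \varphi\ne0\}$ in $\mathbb R\times\mathcal O$. Its component in $\Sigma$ is either not compact, or contains a point $(\lambda,0)$ with $\lambda\ne\lambda_1$.

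We work in units of $c$, and write $T_0=T(0)$.

**i)** Let $X$ consist of the even functions in $\mathring C^{2,\alpha}(R)$ which vanish on the bed, and let $Y$ consist of the even pairs in $\mathring C^\alpha(R)\times\mathring C^{1,\alpha}(\mathbb T)$. Put $\mathcal O=\{\varphi\in X:H'+\varphi_p>0\}$. With $h=H+\varphi$, define
$$F(\lambda,\varphi)=\Big(P\mathcal N(h),\ -P\Big[\frac{1+h_q^2}{2h_p^2}+\lambda h\Big]_{p=0}\Big).$$
By Lemma 3.3, $F_\varphi$ is Fredholm of index zero and the zeros of $F$ are smooth. Those with $\lambda>0$ are gravity waves with drift $D$.

At $\varphi=0$ we have $A=\operatorname{diag}(a,a^3)$, where $a=2\pi/T$. The function $\phi(p)\cos kq$ with $k\ge1$ lies in the kernel when
$$(a^3\phi')'=k^2a\phi,\qquad \phi(p_0)=0,\qquad (a^3\phi')(0)=\lambda\phi(0).$$
There is a non-zero solution, unique up to a factor, exactly when $\lambda$ equals
$$\lambda_k=\min\Big\{\int_{p_0}^0(a^3\phi'^2+k^2a\phi^2)\,dp:\ \phi(p_0)=0,\ \phi(0)=1\Big\}.$$
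These numbers increase strictly with $k$. So the kernel at $\lambda_1$ is spanned by one function $\varphi_*=\phi(p)\cos q$. If $(0,-\varphi_*|_{p=0})$ were in the range, Green's identity would give $\int\varphi_*(q,0)^2dq=0$, which is false. The quoted theorem therefore applies. Let $\Sigma_1$ be the component it provides.

For any $\varphi\in\mathcal O$, consider on the half period $R^+=(0,\pi)\times(p_0,0)$ the quotient
$$\iint_{R^+}A\nabla_R\omega\cdot\nabla_R\omega\ \Big/\int_0^\pi\omega(q,0)^2dq ,$$
among $\omega\in H^1(R^+)$ vanishing on the bed and on the two vertical sides. Its min–max values $\nu_1(h),\nu_2(h),\dots$ are the eigenvalues of a Steklov problem. They depend continuously on $h$, and $0<\nu_1<\nu_2$. The first eigenfunction has a strict sign in $R^+$ and on its open top side, by the maximum principle and Hopf's lemma. Separation of variables gives $\nu_1(H)=\lambda_1$.

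If $F(\lambda,\varphi)=0$ and $\varphi\ne0$, then $h_q\not\equiv0$. By (2.5), $h_q$ is an eigenfunction with eigenvalue $\lambda$. Thus $\Sigma$ is covered by the disjoint closed sets $\{\lambda=\nu_1(h)\}$ and $\{\lambda\ge\nu_2(h)\}$, and so
$$\lambda=\nu_1(h)>0\quad\text{on }\Sigma_1.\tag{4.2}$$
In particular $(\lambda_1,0)$ is the only point of $\Sigma_1$ with $\varphi=0$, and $\Sigma_1$ is not compact.

At every other point of $\Sigma_1$, the function $h_q$ has a strict sign in $R^+$. This sign splits $\Sigma_1\setminus\{(\lambda_1,0)\}$ into two relatively open parts, which are exchanged by the shift $q\mapsto q+\pi$. Let $\mathcal C$ be the part where $h_q<0$, together with $(\lambda_1,0)$. It is closed in $\mathbb R\times\mathcal O$, connected and not compact, and it satisfies i).

We record two facts about the waves in $\mathcal C$. First, on the surface,
$$V(q)^2=V(0)^2+2\lambda\big(\eta(0)-\eta(q)\big),\tag{4.3}$$
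so $V$ is non-decreasing from crest to trough. Second, in the variables $(x,y)$ the numerator of the quotient above is $\iint w^2|\nabla\omega|^2$. Let $\chi$ be a Lipschitz function with $|\chi|\le1$ which vanishes on the bed and for $x=0,\pi$. Taking $\omega=\chi/w$ and using (4.2), we obtain
$$\lambda\int_0^\pi\frac{\chi^2}{w^2}\Big|_{p=0}dq\le2\iint_{\Omega\cap\{0<x<\pi\}}|\nabla\chi|^2+2I .\tag{4.4}$$

**ii)** Assume that $w\ge\delta$ on the surface. In this part constants may depend on $\delta$.

We first bound the height of the crest. On the surface $\int_0^\pi dq/w=T_0/2$, and the points where $w>4\pi/T_0$ contribute at most $T_0/4$. Hence the set
$$E=\{q\in(0,\pi):w(q,0)\le4\pi/T_0\}$$
has measure at least $2m$, where $m=\delta T_0/8$. As $\eta$ is decreasing with mean $d$, we have $\eta(m)\le\pi d/m$, and therefore $\int_m^\pi|\eta'|\le\pi d/m$. It follows that $|\eta'|\le\pi d/m^2$ at some point of $E\cap(m,\pi)$. At that point $V\le C$.

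By monotonicity, $V\le C$ on $[0,m]$, and there $|\eta'|\le V/w\le C$. Hence $\eta(0)\le C$. By (4.3), and because the length of the surface is at most $2\pi+2\eta(0)$,
$$\max_{p=0}V+\Gamma(0)\le C\sqrt{1+\lambda}.$$
Using $|\eta'|\le V/\delta$ on the whole surface, we also get
$$-\oint_{p=0}h_q\,d\ell=2\int_0^\pi|\eta'|\,\frac{V_q}V\,dq\le\frac2\delta\max_{p=0}V .$$
Thus (3.3) gives $I\le C\sqrt{1+\lambda}$.

Next we bound $\lambda$. Since $\eta(0)\ge d$, there is $m'\in(0,m]$, independent of the wave, such that $\eta\ge d/2$ on $[0,m']$. In (4.4) take
$$\chi=\sin(\pi x/m')\min(1,2y/d)\quad\text{for }x<m',$$
and $\chi=0$ otherwise. Since $w\le C$ on this part of the surface, we get $\lambda\le C(1+I)$. Together with the bound on $I$, this shows that $\lambda$ and $I$ are bounded. So are $V$, $|\eta'|$ and $|\ell_q|=\lambda|\eta'|/V^2$ on the surface.

Finally, $\int_0^{\eta}w\,dy=|p_0|$ on each vertical line. By the Cauchy–Schwarz inequality and (3.3),
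$$p_0^2\int_{\mathbb T}\frac{dx}{\eta}\le\iint_\Omega w^2\le\int_{p_0}^0\Gamma\,dp\le C .$$
Since $\eta$ is uniformly Lipschitz, it is bounded below by a positive constant.

All hypotheses of Lemma 3.2 ii), case (b), now hold uniformly. That lemma and Lemma 3.3 ii) bound $h$ in every $C^k$, and bound $w$ above and below. The set in question is therefore compact. By (4.2), $\lambda$ has a positive lower bound on it.

**iii)** This follows from ii), because $\mathcal C$ is not compact.

**iv)** Let $M=\tan\theta_0$. Constants may now depend on $M$, and limits are taken along the sequence. Since $V\cos\theta_0\le w\le V$ and $V$ is smallest at the crest, the crest speed $\varepsilon=V(0)$ tends to zero. This is the first claim. Put
$$L=\log(1/\varepsilon).$$

By (2.2), $\max_{p=0}V\ge2\pi/T_0$. Hence (4.3) gives $\lambda\ge C^{-1}$ and $\max_{p=0}V\le C\sqrt\lambda$. By (3.3),
$$I\le2M\log\frac{\max_{p=0}V}{\varepsilon}+C\,\Gamma(0)\le2ML+C\sqrt\lambda .\tag{4.5}$$

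Let $\rho$ be the distance from the crest, and set
$$\rho_0=\frac{\varepsilon^2}\lambda,\qquad \rho_1=\frac{\min(d,\pi)}{M+3} .$$
In (4.4), let $\chi$ be $x/\max(\rho,\rho_0)$ times a cut-off which equals $1$ for $\rho\le\rho_1$ and $0$ for $\rho\ge2\rho_1$. Then $\iint|\nabla\chi|^2\le C\log(1/\rho_0)$, and $\chi\ge\cos\theta_0$ on the surface for $\rho_0\le q\le\rho_1\cos\theta_0$. Moreover $\lambda\int_0^{\rho_0}V^{-2}dq\le1$, and $V^{-2}$ is non-increasing on $[0,\pi]$. Therefore
$$\lambda\oint_{p=0}V^{-2}dq\le C\big(I+\log(1/\rho_0)\big)\le C\big(L+\sqrt\lambda\big).$$
The integral on the left is bounded below, by (2.2) and the Cauchy–Schwarz inequality. Hence $\lambda\le CL$, and consequently
$$\lambda\oint_{p=0}V^{-2}dq\le CL,\qquad I\le(2M+o(1))L,\qquad \log\frac{\rho_1}{\rho_0}=(2+o(1))L .\tag{4.6}$$

*The inclination.* The sector of radius $\rho_1$ and opening $\pi-2\theta_0$, with vertex at the crest and axis pointing down, lies in the fluid. Let $k(\rho)$ be the mean of $\log w$ over its arc of radius $\rho$. The Cauchy–Schwarz inequality in polar coordinates gives
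$$|k(\rho_1)-k(\rho_0)|^2\le\frac{I\log(\rho_1/\rho_0)}{\pi-2\theta_0}.\tag{4.7}$$
For $\rho\le\rho_1$, apply the trace and Poincaré inequalities in the region
$$\{|x|<\rho,\ \ \eta(0)-(M+2)\rho<y<\eta(x)\}.$$
This region lies in the fluid, and is uniformly Lipschitz after rescaling. Since the Dirichlet integral is scale invariant,
$$\Big|k(\rho)-\frac1\rho\int_0^\rho\log w(q,0)\,dq\Big|\le C\sqrt I=o(L).$$
For $\rho=\rho_0$ the surface average is $-L+O(1)$, by (4.3). For $\rho=\rho_1$ it is at least $\log(\rho_1/T_0)$, by Jensen's inequality. Thus
$$k(\rho_1)-k(\rho_0)\ge(1-o(1))L .$$
Inserting this and (4.6) in (4.7), we find $\pi-2\theta_0\le4M$. This is the inequality $\theta_0\ge\theta_*$.

*The vorticity.* On the surface $\ell_q=-\lambda\eta'/V^2$ and $\theta\eta'\ge C^{-1}\eta'^2$. Hence
$$J(0)=2\oint\theta\,d(V^{-2})=4\lambda\oint\frac{\theta\,\eta'}{V^4}\,dq\ge\frac1{C\lambda}\oint\ell_q^2\,dq .$$
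Let $q_1\in(0,\pi)$ be the point of the surface where $V=2\varepsilon$. By (4.6), $q_1\le C\varepsilon^2L/\lambda$. Since $\int_0^{q_1}\ell_q^2\,dq\ge(\log2)^2/q_1$, we get
$$J(0)\ge\frac1{C\varepsilon^2L}.$$
On the other hand, (4.6) gives $K(0)=\oint V^{-3}ds\le CL/(\lambda\varepsilon)$. By Lemma 3.1 ii), eventually
$$\gamma(0)=\frac{J(0)-T'(0)}{K(0)}\ge\frac{\lambda}{C\varepsilon L^2}.$$
In the original units the surface vorticity is $\sqrt{g/\lambda}\,\gamma(0)$. Since $\lambda\ge C^{-1}$, it tends to $+\infty$. ∎

## 5 The particle trajectories

Two examples show what Theorem 4.2 says about the motion of the water.

### 5.1 Waves with closed orbits

Let $D\equiv0$. Every particle is back at its starting point after one wave period $2\pi/c$. A particle above the bed rises strictly between the passage of a trough and that of the next crest. It then descends along the mirror image of the same arc. Particles on the bed move back and forth on a segment.

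By Lemma 3.1 the vorticity is $\gamma=J/K$. It vanishes on the bed and is strictly positive on every other streamline. This is the sign left open by the forward drift theorem of [9].

A Gerstner wave whose surface particles describe circles of radius $r<1$ has $\max u=rc$ and surface vorticity $2cr^2/(1-r^2)$. Corollary 4.3 thus supplies, at every finite depth, a counterpart of each smooth Gerstner wave. By Theorem 4.2 iv), the slope or the vorticity becomes unbounded as $r\to1$. In Gerstner's family both do.

Closedness of paths depends on the reference frame. For $D\equiv0$ we have $|p_0|=cd$, so the frame is the one with no mean mass transport. The frame used in [9], with zero mean velocity along the bed, is a different one. By (2.4), a change of frame multiplies $2\pi+D$ by a constant. What holds in every frame is that all particles have the same period, so that no layer slips relative to another.

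### 5.2 Layers drifting in opposite directions

Let $Z$ be any closed subset of $[0,d]$, and assign a sign to each component of its complement. There is a smooth function $D>-2\pi$ which vanishes exactly on $Z$ and has these signs.

Theorem 4.2 then gives waves, arbitrarily close to stagnation, whose closed orbits lie exactly at the levels in $Z$. The layers in between drift forward or backward as assigned. In the moving frame all these waves show the same simple pattern of monotone streamlines. That pattern therefore places no restriction on the drift.

## 6 Some comments

Theorem 4.1 describes all smooth steady flows in $\Omega$ without stagnation points, up to reversal of direction. To see this, note that the direction $\theta$ of such a flow is single-valued, and satisfies $\operatorname{div}(V^2\nabla\theta)=0$ and $V^2\theta_n=-VV_s$. On each boundary its values lie in an interval $(j\pi-\pi/2,\,j\pi+\pi/2)$. Suppose that the two intervals were different. Testing the equation with a monotone function of $\theta$, equal to $0$ on the bed and to $1$ on the top, would show that this function is constant, which is absurd. The maximum principle now shows that the flow is unidirectional.

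If the velocity is read as a magnetic field, Theorem 4.1 says that the planar equilibrium problem with prescribed areas between field lines, as posed in [13], has a smooth solution in every such channel. By (4.1), this solution minimizes the magnetic energy among unidirectional fields with the same flux and the same areas.

We have not determined the limiting form of the waves in Theorem 4.2. As in [5], stagnation here means that $u$ approaches $c$. This could happen at a crest that comes to rest, or at a point where the surface turns vertical. Part iv) rules out an approach with bounded slope and bounded vorticity, such as that of irrotational waves to Stokes' corner. We do not expect the angle $\theta_*$ to be sharp. Gerstner's example suggests that the slope is always unbounded along $\mathcal C$, and that the highest wave with closed orbits has a cusp at every depth. We have proved neither statement.
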